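\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{document}

\title[Vorticity growth without boundary or symmetry]{Vorticity growth for the Boussinesq equation without boundary or symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the inviscid Boussinesq equation in $\R^2$ and $\R^3$, and show that for large explicit classes of smooth localized data, the solution cannot exist for all time with vorticity bounded in $L^1\cap L^\infty$. No symmetry is assumed. In $\R^3$ this holds whenever the total mass is nonzero, which is an open and dense condition. In $\R^2$ it holds for every compactly supported density of nonzero mass released from rest, and for every positive density with arbitrary initial velocity. We obtain algebraic growth during the lifespan for nonnegative densities in $\R^3$, and for positive densities with algebraic tails in $\R^2$.
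\end{abstract}

\maketitle

\section{Introduction}
The inviscid Boussinesq equation models an ideal incompressible fluid whose density variations are acted on by gravity. With $\rho(x,t)$ denoting the density, $u(x,t)$ the velocity and $e_d$ the upward unit vector, it reads
\begin{equation}\label{B}
\begin{split}
&\rho_t+u\cdot\nabla\rho=0,\\
&u_t+u\cdot\nabla u=-\nabla p-\rho e_d,\qquad x\in\R^d,\ t>0,\\
&\nabla\cdot u=0,
\end{split}
\end{equation}
where $d=2$ or $3$. We write $\omega$ for the vorticity, and make the following assumptions on the initial data $(\rho_0,u_0)$.
\begin{enumerate}[label=\textbf{(A\arabic*)}]
\item $\rho_0,u_0\in H^k(\R^d)$ for all $k$, $\nabla\cdot u_0=0$, and $\rho_0,\nabla\rho_0,\omega_0\in L^1(\R^d)$.
\item The total mass $m:=\int_{\R^d}\rho_0\,dx$ is not zero.
\end{enumerate}
Under \textbf{(A1)} there is a unique smooth solution on a maximal interval $[0,T)$, and the properties in \textbf{(A1)} persist (see e.g.\ \cite{CN,Dan}). We measure the vorticity by
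\[
M(t):=\sup_{\tau\in[0,t]}\big(\|\omega(\tau)\|_{L^1}+\|\omega(\tau)\|_{L^\infty}\big).
\]
If $\rho_0$ and $\omega_0$ have compact support, then the support of $\omega(t)$ has bounded volume, and $M(t)$ is comparable to $\sup_{\tau\le t}\|\omega(\tau)\|_{L^\infty}$.

Smooth ideal flows are now known to be able to form singularities. A different question, which goes back to Yudovich \cite{Yu1} (see the survey \cite{DE}), is whether unbounded growth is the rule for ideal fluids, or only happens for specially prepared data. We address this question for \eqref{B}. For each dimension, we first recall what is known and then state our results.

\subsection{The two-dimensional case}
Here $\omega=\partial_1u_2-\partial_2u_1$ satisfies
\begin{equation}\label{vort}
\omega_t+u\cdot\nabla\omega=-\partial_1\rho,\qquad u=\frac1{2\pi}\frac{x^\perp}{|x|^2}*\omega ,\qquad x^\perp=(-x_2,x_1).
\end{equation}
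Finite-time blow-up from smooth data was established in the half-plane by Chen--Hou \cite{CH}. In the whole plane, blow-up was obtained by Elgindi--Pasqualotto \cite{EP} for $C^{1,\alpha}$ data, and by Alp\"oge--Buckmaster \cite{AB} with a smooth force. Recently, Chen--Hou--Xiang \cite{CHX} constructed smooth unforced blow-up solutions on $\mathbb T^2$. Shao--Wei--Zhang \cite[Theorem 1.4]{SWZ} report that in $\R^2$, for each smooth initial velocity, \emph{some} smooth density leads to blow-up. The data in all these works are carefully designed.

Growth for broad classes of data has so far been tied to walls or to symmetry. The use of trajectories on a wall to force growth goes back to Yudovich \cite{Yu1,Yu2} and Serre \cite{Se}. Our starting point is the work of Kiselev--Park--Yao \cite{KPY}. In a periodic strip, they proved $\|\omega(t)\|_{L^\infty}\gtrsim t^3$ under symmetry and sign conditions, and $\|\omega(t)\|_{L^1}\gtrsim t$ when suitable curves join the two walls. On $\mathbb T^2$ they proved growth of $\nabla\rho$ for symmetric data, but their argument gives no growth of $\omega$ there \cite[Remark 3.2]{KPY}. To our knowledge, no result shows that vorticity growth is unavoidable for a broad class of localized data in the plane.

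Our first result does this for all positive densities. The initial velocity is arbitrary.

\begin{theorem}\label{thm_pos}
Let $d=2$, and assume \textbf{\textup{(A1)}} and $\rho_0>0$ in $\R^2$. There are a universal constant $C_*$ and a constant $M_0(\rho_0)$ such that
\begin{equation}\label{main_pos}
t\le \Big(\frac{M}{\min_{|x|\le M^3}\rho_0}\Big)^{C_*}\quad\text{ for all }t\in[0,T)\text{ and }M\ge\max\{M(t),M_0\}.
\end{equation}
Thus either $T<\infty$, or $M(t)\to\infty$ as $t\to\infty$. If $\rho_0(x)\gtrsim(1+|x|)^{-N}$, there are $\theta(N)>0$ and $T_0(\rho_0)$ such that
\begin{equation}\label{rate2}
M(t)\ge t^{\theta}\quad\text{ for all }t\in[T_0,T).
\end{equation}
\end{theorem}

For densities with a Gaussian lower bound, \eqref{main_pos} gives $M(t)\gtrsim(\log t)^{1/6}$.

Next we turn to compactly supported densities, which may change sign. A \emph{regular level curve} is a simple closed curve on which $\rho_0$ is constant and $\nabla\rho_0\neq0$. We call the bounded open set enclosed by such a curve a \emph{cap}.

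\begin{theorem}\label{thm_cpt}
Let $d=2$, assume \textbf{\textup{(A1)}}--\textbf{\textup{(A2)}}, and let $\rho_0$ and $\omega_0$ have compact support. Suppose that $u_0\equiv0$, or that $\supp\omega_0$ is contained in a cap. Then either $T<\infty$, or
\[
\limsup_{t\to\infty}\|\omega(t)\|_{L^\infty}=\infty .
\]
\end{theorem}

\begin{remark}
Both theorems apply to arbitrarily small densities. Hence every solution of the 2D Euler equation satisfying \textbf{\textup{(A1)}}, steady or not, is an unstable solution of \eqref{B}. This is a whole-plane counterpart of \cite[Remark 3.3]{KPY}.
\end{remark}

\begin{remark}\label{rmk_magnus}
We do not expect Theorem~\ref{thm_cpt} to hold for all initial velocities. Formally, a vortex with mass $m$ and circulation $\Gamma\ne0$ can drift horizontally forever at speed $m/\Gamma$, with its weight balanced by the Magnus force. Buoyant vortex pairs spread in this way; see Turner \cite{Tu}.
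\end{remark}

The proofs show that the drift in Remark~\ref{rmk_magnus} is the only way to keep the vorticity bounded, and then rule it out. Suppose that $M(t)$ is bounded. At large scales the quadratic term in \eqref{B} is negligible, so the vorticity is a linear response to the weight of the fluid. This forces the mass to move at a linear rate. Only concentrated mass can move so fast, and a concentrated mass must carry circulation.

The second ingredient is that bounded vorticity forces all particles on a level curve of $\rho$ to have the same time-averaged height. A level curve that becomes long must therefore be almost exactly flat. Under our assumptions the drifting mass trails such a curve behind it. But the far field of a vortex is not a uniform vertical motion, so it would push fluid through the flat curve, which is impossible.

\subsection{The three-dimensional case}
When $\rho\equiv0$, \eqref{B} is the 3D Euler equation, for which blow-up from smooth data was recently obtained in \cite{OAI} (see also \cite{Zh,SWZ}). Infinite-in-time vorticity growth in $\R^3$ is known for anti-parallel axisymmetric flows without swirl \cite{CJ,EY}, and the optimal rate $t^{4/3}$ is attained by the example in \cite{Col}. These growth results rely on symmetry. For the Boussinesq equation with viscosity and thermal diffusion, Brandolese--Schonbek \cite{BS} showed that \textbf{(A2)} leads to growth of the kinetic energy. Without dissipation, we prove that \textbf{(A2)} alone is incompatible with bounded vorticity.

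\begin{theorem}\label{thm_3d}
Let $d=3$, and assume \textbf{\textup{(A1)}}--\textbf{\textup{(A2)}}. Then either $T<\infty$, or $M(t)\to\infty$ as $t\to\infty$. If in addition $\rho_0\ge0$, there are $c(\rho_0)>0$ and $T_0(\rho_0)$ such that
\begin{equation}\label{rate3}
M(t)\ge c\,t^{1/19}\quad\text{ for all }t\in[T_0,T).
\end{equation}
\end{theorem}

Thus all data that lead to a global solution with $M(t)$ bounded lie in the closed hyperplane $\{m=0\}$. In particular, growth or blow-up occurs on an open and dense subset of the class \textbf{(A1)}.

\begin{remark}
As in \cite{KPY}, our results do not decide whether $T$ is finite. The exponents in \eqref{rate2} and \eqref{rate3} are small, and we do not expect them to be sharp. We obtain no rate in Theorem~\ref{thm_cpt} or for sign-changing densities, and we do not treat $m=0$.
\end{remark}

Several of our tools are classical. The symmetrization in Lemma~\ref{lem_lin} is due to Delort and Schochet \cite{De,Sch}. Rescaling the vorticity by $x/t$ and studying the limit measure follows Iftimie--Lopes Filho--Nussenzveig Lopes \cite{ILN}. Lemma~\ref{lem_flat} starts from the Cauchy form of the vorticity equation, and is a pointwise version of the circulation identity used in \cite{KPY}. The test function in Lemma~\ref{lem_test} is the elliptic load of airfoil theory.

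\section{Large scale dynamics and growth for the 3D Boussinesq equation}

Throughout the paper, $\Phi_t$ is the flow map of $u$, and $C,c>0$ are constants that may depend on $\rho_0$ and on fixed test functions. The letter $M\ge1$ always denotes an upper bound for $M(t)$ on the time interval under consideration. By the Biot--Savart law,
\[
\|u(t)\|_{L^\infty}\le U:=C_0M
\]
with a universal $C_0\ge1$. In Sections~\ref{s21} and \ref{s22} the dimension may be $2$ or $3$.

\subsection{Evolution of vorticity moments}\label{s21}
Let $\omega^{(1)}:=\omega$ if $d=2$. If $d=3$, let $\omega^{(1)}:=-\omega_2$ and $\omega^{(2)}:=\omega_1$.

\begin{lemma}\label{lem_lin}
For $1\le i\le d-1$ and any $\chi\in C_b^2(\R^d)$,
\begin{equation}\label{lin}
\Big|\frac d{dt}\int\chi\,\omega^{(i)}dx-\int\rho\,\partial_i\chi\,dx\Big|\le CM^2\|\nabla^2\chi\|_{L^\infty}.
\end{equation}
\end{lemma}

\begin{proof}
If $d=2$, by \eqref{vort} the difference equals
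\[
\int\omega\,u\cdot\nabla\chi\,dx=\frac1{4\pi}\iint\frac{(\nabla\chi(x)-\nabla\chi(y))\cdot(x-y)^\perp}{|x-y|^2}\,\omega(x)\omega(y)\,dxdy .
\]
If $d=3$, we have $\omega_t+\nabla\times(\nabla\cdot(u\otimes u))=(-\partial_2\rho,\partial_1\rho,0)$. The difference is then at most $C\|\nabla^2\chi\|_{L^\infty}\|u\|_{L^2}^2$, and $\|u\|_{L^2}\le C\|\omega\|_{L^{6/5}}\le CM$.
\end{proof}

The next lemma says that diffuse mass moves slowly.

\begin{lemma}\label{lem_speed}
For any $0\le f\in L^1\cap L^\infty(\R^d)$ and $r\in(0,\infty]$,
\[
\int f|u|\,dx\le CM\Big(\|f\|_{L^\infty}^{1-\frac1d}Q^{\frac1d}+r^{1-d}\|f\|_{L^1}\Big),\quad\text{ where }Q:=\sup_y\int_{B(y,r)}f\,dx.
\]
\end{lemma}

\begin{proof}
The left side is at most $C\|\omega\|_{L^1}\sup_y\int f(x)|x-y|^{1-d}dx$. For any $\eps>0$, the last integral is at most $C\eps\|f\|_{L^\infty}+\eps^{1-d}Q+r^{1-d}\|f\|_{L^1}$. Optimize in $\eps$.
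\end{proof}

\subsection{A Magnus law for concentrated mass}\label{s22}
For $\lambda\ge1$ and $\tau\in[0,1]$, let $\mu^{i,\lambda}_\tau$ be the image of the measure $\omega^{(i)}(x,\lambda\tau)\,dx$ under $x\mapsto x/\lambda$.

\begin{proposition}\label{prop_magnus}
Assume \textbf{\textup{(A1)}}--\textbf{\textup{(A2)}}, $T=\infty$, and $M(t)\le M$ for all $t$. Then along a sequence $\lambda\to\infty$, the measures $\mu^{i,\lambda}_\tau$ converge weakly-$*$ for every $\tau$ to finite measures $\mu^i_\tau$, which are weakly-$*$ continuous in $\tau$. Moreover, there exist $\tau_0\in(0,1)$, $X_0,W\in\R^d$ and $m_0\ne0$ such that
\begin{equation}\label{magnus}
\mu^i_{\tau_0}(\{X_0\})\,W=m_0\,e_i\quad\text{ for all }1\le i\le d-1.
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1. The limit.} Let $\mathcal P$ be the space of $U$-Lipschitz paths $X:[0,1]\to\R^d$ with the uniform topology. Let $\pi^\pm_\lambda$ be the images of the measures $\rho_0^\pm(a)\,da$ under the map
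\[
a\mapsto\big(\tau\mapsto\lambda^{-1}\Phi_{\lambda\tau}(a)\big)\in\mathcal P .
\]
These families are tight, so along a sequence they converge to measures $\pi^\pm$ carried by paths with $X(0)=0$. Put $\pi:=\pi^++\pi^-$. Denote by $\alpha_\tau$ and $\sigma_\tau$ the images of $\pi$ and $\pi^+-\pi^-$ under $X\mapsto X(\tau)$. They are the limits of the rescaled measures $|\rho(x,\lambda\tau)|dx$ and $\rho(x,\lambda\tau)dx$, and $\sigma_0=m\delta_0$.

Apply \eqref{lin} to $\chi(x/\lambda)$. In the variable $\tau$ the error term is $O(M^2/\lambda)$. Hence $\tau\mapsto\int\chi\,d\mu^{i,\lambda}_\tau$ is equicontinuous, the limits $\mu^i_\tau$ exist along a subsequence, and
\begin{equation}\label{limit_eq}
\partial_\tau\mu^i_\tau+\partial_i\sigma_\tau=0\quad\text{ in the sense of distributions.}
\end{equation}

\noindent\textbf{Step 2. The Magnus law.} Fix any $X\in\mathcal P$, $g\in C_c^\infty(0,1)$ and $\chi\in C_c^\infty(\R^d)$. Test \eqref{limit_eq} with $\eps g(\tau)\chi\big((x-X(\tau))/\eps\big)$, which is justified by mollifying $X$. As $\eps\to0$, dominated convergence gives
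\[
\int_0^1g(\tau)\Big(-\dot X(\tau)\cdot\nabla\chi(0)\,\mu^i_\tau(\{X(\tau)\})+\partial_i\chi(0)\,\sigma_\tau(\{X(\tau)\})\Big)d\tau=0 .
\]
Therefore $\mu^i_\tau(\{X(\tau)\})\dot X(\tau)=\sigma_\tau(\{X(\tau)\})e_i$ for a.e.\ $\tau$. It remains to find $X\in\mathcal P$ such that
\begin{equation}\label{goal}
\sigma_\tau(\{X(\tau)\})\ne0\quad\text{ on a set of times of positive measure.}
\end{equation}

\noindent\textbf{Step 3. Only atoms move.} We claim that
\begin{equation}\label{still}
\dot X(\tau)=0\quad\text{ for $\pi\otimes d\tau$-a.e.\ $(X,\tau)$ with }\alpha_\tau(\{X(\tau)\})=0 .
\end{equation}
For $\eps>0$, the set $F_\eps:=\{(x,\tau):\alpha_\tau(\{x\})\ge\eps\}$ is closed, since $\alpha_\tau$ is weakly continuous in $\tau$. Let $0\le\zeta\le1$ be continuous and vanish on $F_\eps$. Apply Lemma~\ref{lem_speed} at time $\lambda\tau$ with $f=\zeta(x/\lambda,\tau)|\rho|$ and $r=\sqrt\lambda$. Balls of radius $r$ shrink to points after rescaling, so
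\[
\limsup_{\lambda\to\infty}Q\le\sup_x\zeta(x,\tau)\alpha_\tau(\{x\})\le\eps .
\]
The functional $X\mapsto\int_0^1\zeta(X(\tau),\tau)|\dot X(\tau)|d\tau$ is lower semicontinuous on $\mathcal P$. It follows that
\[
\int_{\mathcal P}\int_0^1\zeta(X(\tau),\tau)|\dot X(\tau)|\,d\tau\,d\pi\le CM\eps^{1/d}.
\]
Letting $\zeta$ increase to the indicator of the complement of $F_\eps$, and then $\eps\to0$, we obtain \eqref{still}.

\noindent\textbf{Step 4. Conclusion.} Suppose that \eqref{goal} fails for all $X\in\mathcal P$. By Fubini's theorem, for a.e.\ $\tau$ we have $\sigma_\tau(\{x\})=0$ at every atom $x$ of $\alpha_\tau$. Two Lipschitz paths have the same derivative a.e.\ on the set where they coincide. By Fubini's theorem again, for a.e.\ $\tau$ and every atom $x$ of $\alpha_\tau$, $\pi$-almost all paths with $X(\tau)=x$ share one velocity $v_\tau(x)$. Using \eqref{still}, for $\chi\in C_c^\infty(\R^d)$ and a.e.\ $\tau$ we get
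\[
\frac d{d\tau}\int\chi\,d\sigma_\tau=\int\nabla\chi(X(\tau))\cdot\dot X(\tau)\,d(\pi^+-\pi^-)=\sum_{x}\nabla\chi(x)\cdot v_\tau(x)\,\sigma_\tau(\{x\})=0,
\]
where the sum is over the atoms of $\alpha_\tau$. Hence $\sigma_\tau=m\delta_0$ for all $\tau$. But then \eqref{goal} holds for $X\equiv0$, a contradiction.
\end{proof}

\subsection{Infinite-in-time growth in three dimensions}

\begin{proof}[\textbf{\textup{Proof of Theorem~\ref{thm_3d}}}]
If $T=\infty$ and $M(t)$ is bounded, then \eqref{magnus} says that both $e_1$ and $e_2$ are multiples of $W$. This is impossible, and the first statement follows.

Now let $\rho_0\ge0$. Fix $t\in[1,T)$, and set $M:=\max\{M(t),1\}$ and $r:=\sqrt{Mt}$. Let $\eta_r$ be the centered Gaussian probability density on $\R^2$ with variance $r^2$. Define functions of the horizontal variable $x_h\in\R^2$ by
\[
f(s):=\eta_r*\int_\R\rho(\cdot,x_3,s)\,dx_3,\qquad S:=\int_0^tf(s)\,ds .
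\]
For $\zeta\in C_c^\infty(\R^2)$, apply \eqref{lin} with $\chi(x)=(\eta_r*\zeta)(x_h)$ and integrate in time. This gives
\[
\Big|\int S\,\partial_i\zeta\,dx_h\Big|\le(2M+CM^2tr^{-2})\|\zeta\|_{L^\infty}\quad\text{ for }i=1,2 .
\]
Thus $\|\nabla S\|_{L^1(\R^2)}\le CM$, and by the Sobolev inequality
\begin{equation}\label{SL2}
\|S\|_{L^2(\R^2)}\le CM .
\end{equation}

We first use \eqref{SL2} to show that the mass is diffuse on average. Let
\[
q(s):=\iint_{|x-y|\le r}\rho(x,s)\rho(y,s)\,dxdy .
\]
Particles move by at most $r$ in time $r/U\le t$, and $\eta_r*\eta_r\ge cr^{-2}$ on $B(0,2r)$. So $\int f(s)f(s')\,dx_h\ge cr^{-2}q(s)$ whenever $|s-s'|\le r/U$. Since $f\geq0$, expanding $\|S\|_{L^2}^2$ yields
\begin{equation}\label{q_bd}
\int_0^tq(s)\,ds\le CM^3r .
\end{equation}
By the Biot--Savart law and the Cauchy--Schwarz inequality,
\[
\int\rho|u|\,dx\le C\|\omega\|_{L^2}\big\||x|^{-2}*\rho\big\|_{L^2}\le CM\Big(\iint\frac{\rho(x)\rho(y)}{|x-y|}dxdy\Big)^{\frac12}\le CM\big(q^{\frac13}+r^{-\frac12}\big).
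\]
In the last step we bounded the double integral by $C(\eps^2+q/\eps+1/r)$ and took $\eps=q^{1/3}$. With \eqref{q_bd} and H\"older's inequality, the total distance travelled by the mass satisfies
\[
\mathcal D:=\int_0^t\int\rho|u|\,dxds\le CMt\big((M^3r/t)^{\frac13}+r^{-\frac12}\big).
\]

On the other hand, \eqref{SL2} forces the mass to travel far. By Chebyshev's inequality, half of the mass stays in the ball of radius $L:=C(1+\mathcal D)$ during $[0,t]$. Hence the integral of $S$ over $\{|x_h|\le L+r\}$ is at least $ct$, and \eqref{SL2} gives $t\le CM(L+r)$. Inserting the bound for $\mathcal D$ and dividing by $t$, we arrive at
\[
1\le C\big(M^{\frac{19}6}t^{-\frac16}+M^{\frac74}t^{-\frac14}+M^{\frac32}t^{-\frac12}\big).
\]
This implies $M\ge ct^{1/19}$, which is \eqref{rate3}.
\end{proof}

\section{Infinite-in-time growth for the 2D Boussinesq equation}

From now on $d=2$. We work on a time interval $[0,t_*]$ on which $M(t)\le M$, and we assume $M\ge M_0(\rho_0)$ with $M_0$ large.

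\subsection{Long level curves are flat}
For a cap $D$, we write $D_t:=\Phi_t(D)$, and we call $\oint_{\partial D}|\nabla\rho_0|^{-1}ds$ the \emph{period} of $D$. Two regular level curves are equal or disjoint, so two caps are nested or disjoint. Since $\rho$ is constant on $\partial D_t$, \eqref{vort} gives
\begin{equation}\label{kelvin}
\int_{D_t}\omega(x,t)\,dx=\int_D\omega_0\,dx .
\end{equation}

\begin{lemma}\label{lem_flat}
Let $D$ be a cap with period at most $P$, where $P\ge1$. Let $\delta\in(0,1)$ and $B:=(MP/\delta)^{30}$. There are a $U$-Lipschitz function $Z$ on $[0,t_*-B]$ and functions $h_t\ge0$ on $\R$, with $\|h_t\|_{L^1}+\|h_t\|_{L^\infty}\le B/2$, such that
\begin{equation}\label{flat}
|x_2-Z(t)|\le3\delta+h_t(x_1)\quad\text{ for all }x\in\partial D_t,\ t\in[0,t_*-B].
\end{equation}
In particular, $|x_2-Z(t)|\le B$ on $D_t$.
\end{lemma}

\begin{proof}
Parametrize $\partial D$ by a solution of $a'(\varsigma)=\nabla^\perp\rho_0(a(\varsigma))$, which has period at most $P$. The map $\Phi_s$ preserves area and transports $\rho$, so $\partial_\varsigma\Phi_s(a(\varsigma))=\nabla^\perp\rho(\Phi_s(a(\varsigma)),s)$. The second component of this vector is $\partial_1\rho$. Denoting the second component of $\Phi_s$ by $\Phi_s^2$, we deduce from \eqref{vort} that
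\[
\partial_\varsigma\int_{t_1}^{t_2}\Phi^2_s(a(\varsigma))\,ds=\omega(\Phi_{t_1}(a(\varsigma)),t_1)-\omega(\Phi_{t_2}(a(\varsigma)),t_2).
\]
Consequently,
\begin{equation}\label{heights}
\Big|\int_{t_1}^{t_2}\big(\Phi_s^2(a)-\Phi_s^2(b)\big)ds\Big|\le2MP\quad\text{ for all }a,b\in\partial D .
\end{equation}
Fix $b\in\partial D$, and set $H:=MP/\delta$ and $Z(t):=H^{-1}\int_t^{t+H}\Phi^2_s(b)\,ds$. By \eqref{heights},
\begin{equation}\label{dev}
|\Phi_t^2(a)-Z(t)|\le2\delta+\int_t^{t+H}|u(\Phi_s(a),s)|\,ds\quad\text{ for all }a\in\partial D .
\end{equation}
The integral is always at most $UH$. It is at most $\delta$ if the function $F(y):=\sup_{s\in[t,t+H]}|u(y,s)|$ satisfies $F\le\delta/H$ on $B(\Phi_t(a),1)$.

It remains to cover the set $\{F>\delta/H\}$. We have $\|u\|_{W^{1,4}}\le CM$. Since the Leray projection is bounded on $L^4$, \eqref{B} gives $\|u_t\|_{L^4}\le CM^2$. Hence $\|F\|_{L^4}\le CM^2H$, and the $C^{1/2}$ seminorm of $F$ is at most $CM$. If $F(y)>\delta/H$, then $F>\delta/(2H)$ on a disc of radius $c\delta^2(MH)^{-2}$ around $y$. So a $2$-separated subset of $\{F>\delta/H\}$ has at most $CM^{12}H^{12}\delta^{-8}$ points.

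Let $E_t$ be the horizontal projection of the $1$-neighborhood of $\{F>\delta/H\}$. We have shown that $|E_t|\le CM^{12}H^{12}\delta^{-8}$. By \eqref{dev}, the function $h_t:=UH\,1_{E_t}$ has the required properties.
\end{proof}

Fluid cannot cross a level curve. The next lemma uses this to show that along a long level curve, the vertical velocity is nearly independent of $x_1$ in an averaged sense. For a function $\varphi$ supported in $[-1,1]$, define
\[
k_\varphi(y):=\frac1{2\pi}\int_\R\varphi(s)\frac{s-y_1}{(s-y_1)^2+y_2^2}\,ds .
\]
If $\varphi\in W^{1,3/2}(\R)$, then $k_\varphi$ is continuous on $\R^2$ and vanishes at infinity. Given $x_0\in\R$ and $\ell\ge1$, the Biot--Savart law shows that
\begin{equation}\label{defV}
V(t):=\int_\R\varphi\Big(\frac{x_1-x_0}\ell\Big)u_2(x_1,Z(t),t)\,dx_1=\int_{\R^2}k_\varphi\Big(\frac{y-(x_0,Z(t))}\ell\Big)\omega(y,t)\,dy .
\end{equation}

\begin{lemma}\label{lem_flux}
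In the setting of Lemma~\ref{lem_flat}, let $\varphi\in W^{1,3/2}(\R)$ be supported in $[-1,1]$. Let $0\le t_1<t_2\le t_*-B$ with $U(t_2-t_1)\le\ell$. Suppose that two particles of $\partial D$ stay on opposite sides of the strip $\Sigma:=\{|x_1-x_0|\le\ell\}$ during $[t_1,t_2]$. Then
\begin{equation}\label{flux}
\Big|\int_{t_1}^{t_2}V(t)\,dt-\ell\big(Z(t_2)-Z(t_1)\big)\int_\R\varphi\,ds\Big|\le C\big(\delta\ell+B\ell^{2/3}\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\gamma_t\subset\partial D_t$ be a material arc running from the left particle to the right one. For $x\in\Sigma\setminus\gamma_t$, let $\Theta(x,t)$ be the total increment of $\arg(y-x)$ as $y$ runs along $\gamma_t$. The directions from $x$ to the two endpoints are different, so $\Theta\ne0$. The function $\Theta$ is continuous off the arc, and particles off the arc never reach it. Therefore $1_{\{\Theta>0\}}$ is transported by $u$ inside $\Sigma$.

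If the vertical ray going up from $x$ misses $\gamma_t$, then $\Theta>0$. If the ray going down misses $\gamma_t$, then $\Theta<0$. By \eqref{flat}, the function $g:=1_{\{\Theta>0\}}-1_{\{x_2>Z(t)\}}$ satisfies
\begin{equation}\label{g_bd}
\int_\R|g(x_1,x_2,t)|\,dx_2\le6\delta+2h_t(x_1)\quad\text{ for a.e.\ $x_1$ with }|x_1-x_0|\le\ell .
\end{equation}
In $\Sigma$ it solves $g_t+\nabla\cdot(ug)=-(u_2-\dot Z)\,\delta_{\{x_2=Z(t)\}}$. Testing with $\phi(x_1):=\varphi((x_1-x_0)/\ell)$ gives
\[
V(t)-\ell\dot Z(t)\int\varphi\,ds=-\frac d{dt}\int\phi g\,dx+\int\phi'u_1g\,dx .
\]
By \eqref{g_bd} and H\"older's inequality,
\[
\int|\phi g|\,dx\le C(\delta\ell+B),\qquad\int|\phi'g|\,dx\le C\delta+2\|\phi'\|_{L^{3/2}}\|h_t\|_{L^3}\le C(\delta+B\ell^{-1/3}).
\]
Integrating in time and using $U(t_2-t_1)\le\ell$ proves \eqref{flux}.
\end{proof}

\subsection{Growth for compactly supported densities}

\begin{proof}[\textbf{\textup{Proof of Theorem~\ref{thm_cpt}}}]
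Towards a contradiction, assume that $T=\infty$ and $\|\omega(t)\|_{L^\infty}$ is bounded. Let $K:=\{\nabla\rho_0\ne0\}\cup\supp\omega_0$. By \eqref{vort}, $\omega(\cdot,t)$ vanishes outside $\Phi_t(K)$, so $M(t)\le M$ for some $M$ and all $t$. We apply Proposition~\ref{prop_magnus} and drop the index $i=1$. By \eqref{magnus},
\[
\Gamma:=\mu_{\tau_0}(\{X_0\})\ne0 .
\]

\noindent\textbf{Step 1. Most of the vorticity lies in caps with zero circulation.} By Sard's theorem and the coarea formula, a.e.\ point of $\{\nabla\rho_0\ne0\}$ lies on a regular level curve. Such a point belongs to a cap bounded by a nearby level curve. Thus finitely many caps cover $K$ up to a set of area at most $|\Gamma|/(2M)$. If $u_0\not\equiv0$, we include among them the cap $D^*$ containing $\supp\omega_0$.

Keep only the maximal caps $D^1,\dots,D^N$ in this family. They are disjoint, and each one contains $D^*$ or is disjoint from it. Since $u_0\in L^2$, we have $\int\omega_0\,dx=0$. Using \eqref{kelvin}, we conclude that for all $t$,
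\begin{equation}\label{caps}
\int_{D^j_t}\omega\,dx=0\ \text{ for all }j,\qquad\int_{\R^2\setminus\bigcup_jD^j_t}|\omega|\,dx\le\frac{|\Gamma|}2 .
\end{equation}

\noindent\textbf{Step 2. The atom lies on a long level curve.} Let $Z^j$ be given by Lemma~\ref{lem_flat} for $D^j$. Along a further subsequence, $\lambda^{-1}Z^j(\lambda\tau)$ converges uniformly to a function $z^j(\tau)$. The limit does not depend on $\delta$, because $Z^j(t)$ stays within a bounded distance of the height of $D^j_t$. We may also assume that the sets $\lambda^{-1}D^j_{\lambda\tau_0}$ converge to horizontal segments $I^j\times\{z^j(\tau_0)\}$, which may reduce to points.

Suppose that every segment containing $X_0$ reduces to a point. Let $\chi\in C_c(\R^2)$ satisfy $0\le\chi\le1$, be equal to $1$ near $X_0$, and vanish near the other segments. By \eqref{caps}, $|\int\chi\,d\mu_{\tau_0}|\le|\Gamma|/2$. Shrinking the support of $\chi$ gives $|\Gamma|\le|\Gamma|/2$, which is false. So for some $j$, the point $X_0$ belongs to a segment of positive length. We fix this $j$ and omit it from the notation.

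\noindent\textbf{Step 3. A long level curve carries no atom.} Write $X_0=(\xi,z(\tau_0))$. We may assume that $[\xi,\xi+4\eps]\subset I$ for all small $\eps$, since the case of an interval to the left is symmetric. Let $\varphi\not\equiv0$ be smooth, odd and supported in $[-1,1]$, with $s\varphi(s)\ge0$. Then $\int\varphi\,ds=0$ and $k_\varphi(\pm2,0)\ne0$.

Apply Lemma~\ref{lem_flux} with
\[
x_0=\lambda(\xi+2\eps),\qquad\ell=\lambda\eps,\qquad[t_1,t_2]=[\lambda\tau_0,\lambda(\tau_0+h)],
\]
where $0<h\le\min\{\eps/(2U),1-\tau_0\}$. For large $\lambda$, the particles that are leftmost and rightmost on $\partial D_{t_1}$ stay on opposite sides of the strip. Divide \eqref{flux} by $\lambda$, let $\lambda\to\infty$, and then let $\delta\to0$. By \eqref{defV}, we get
\[
\int_{\tau_0}^{\tau_0+h}\int k_\varphi\Big(\frac{y-(\xi+2\eps,z(\tau))}\eps\Big)d\mu_\tau(y)\,d\tau=0 .
\]
The inner integral is continuous in $\tau$, so it vanishes at $\tau_0$:
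\[
\int k_\varphi\Big(\frac{y-X_0}\eps-2e_1\Big)d\mu_{\tau_0}(y)=0 .
\]
As $\eps\to0$, dominated convergence yields $\Gamma\,k_\varphi(-2,0)=0$. This contradiction finishes the proof.
\end{proof}

\subsection{Growth for positive densities}
For a nonnegative density, the compactness argument can be replaced by a direct estimate. It uses the following test function, which is constructed in the appendix.

\begin{lemma}\label{lem_test}
There is $\varphi\in W^{1,3/2}(\R)$, supported in $[-1,1]$ and with $\int\varphi\,ds=0$, such that $k_\varphi\in C^{1/2}(\R^2)$ and $\partial_1k_\varphi\ge-C$ in $\R^2$. Moreover, for all small $\kappa>0$,
\[
\partial_1k_\varphi\ge c\kappa^{-1/2}\quad\text{ on the two discs }B\big(\pm(1+10\kappa)e_1,5\kappa\big).
\]
\end{lemma}

The \emph{width} of a set is the length of its horizontal projection. We now show that a wide cap cannot contain concentrated mass.

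\begin{proposition}\label{prop_diffuse}
Let $\rho_0\ge0$, and let $D$ be a cap with period at most $P$, where $P\ge1$. Set $\kappa:=M^{-12}$. There is a universal constant $C_1$ with the following property. If $\ell\ge(MP)^{C_1}$, $t+\ell\le t_*$, and $D_t$ has width at least $10\ell$, then
\[
\int_{B(x,\kappa\ell)}\rho(y,t)\,dy\le C\sqrt\kappa\quad\text{ for all }x\in D_t .
\]
\end{proposition}

\begin{proof}
Fix $x\in D_t$, and denote the integral by $q$. Set
\[
\tau:=\frac{\kappa\ell}U,\qquad\delta:=\Big(\frac\tau\ell\Big)^2,\qquad\eps:=\Big(\frac\tau{M\ell}\Big)^2 .
\]
Up to universal constants, $\delta$ and $\eps$ are fixed negative powers of $M$. Take $Z$ and $B$ from Lemma~\ref{lem_flat}. For $C_1$ large, we have
\begin{equation}\label{small}
B\ell^{2/3}\le\delta\ell,\qquad B\le\kappa\ell/2,\qquad\ell^{-1}\le\eps,\qquad M^2\eps^{-3/2}\le\ell .
\end{equation}
One horizontal end of $D_t$ is at horizontal distance at least $5\ell$ from $x$. We assume that it is the left end; otherwise we use the other disc in Lemma~\ref{lem_test}. Put $x_0:=x_1-(1+10\kappa)\ell$. During $[t,t+3\tau]$ particles move by at most $3\kappa\ell$. So Lemma~\ref{lem_flux} applies on every subinterval of $[t,t+3\tau]$, and by \eqref{small} the right side of \eqref{flux} is at most $C\delta\ell$.

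We first apply \eqref{flux} with a smooth test function of integral one. Since $|V|\le CM$ by \eqref{defV}, we obtain
\begin{equation}\label{Zbd}
|Z(s)-Z(t)|\le C(M\tau/\ell+\delta)\le C\quad\text{ for all }s\in[t,t+3\tau].
\end{equation}
From now on, let $\varphi$ be the function from Lemma~\ref{lem_test}. It has mean zero, so \eqref{flux} gives
\begin{equation}\label{Vsmall}
\Big|\frac1\tau\int_t^{t+\tau}V\,ds\Big|+\Big|\frac1\tau\int_{t+2\tau}^{t+3\tau}V\,ds\Big|\le\frac{C\delta\ell}\tau=\frac{C\tau}\ell .
\end{equation}

Next we show that concentrated mass makes $V$ increase. Let $k^\eps$ be a standard mollification of $k_\varphi$ at scale $\eps$, and set
\[
\widetilde V(s):=\int k^\eps\Big(\frac{y-(x_0,Z(t))}\ell\Big)\omega(y,s)\,dy .
\]
Since $k_\varphi\in C^{1/2}$, we have $\|\nabla^2k^\eps\|_{L^\infty}\le C\eps^{-3/2}$. By \eqref{Zbd} and \eqref{small}, we also have
\begin{equation}\label{Vclose}
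|V-\widetilde V|\le CM(\eps^{1/2}+\ell^{-1/2})\le C\tau/\ell\quad\text{ on }[t,t+3\tau].
\end{equation}
The particles that are in $B(x,\kappa\ell)$ at time $t$ stay in $B(x,4\kappa\ell)$ during $[t,t+3\tau]$. Recall that $|x_2-Z(t)|\le\kappa\ell/2$, and note that $\eps\le\kappa/2$. Lemma~\ref{lem_test} therefore gives $\partial_1k^\eps\ge c\kappa^{-1/2}$ at the rescaled positions of these particles, while $\partial_1k^\eps\ge-C$ everywhere. Using $\rho\ge0$, \eqref{lin} and \eqref{small}, we find
\[
\widetilde V'(s)\ge\frac{cq\kappa^{-1/2}-Cm}\ell-\frac{CM^2\eps^{-3/2}}{\ell^2}\ge\frac{cq\kappa^{-1/2}-C}\ell\quad\text{ on }[t,t+3\tau].
\]
Comparing this with \eqref{Vsmall} and \eqref{Vclose} yields $q\kappa^{-1/2}\le C$.
\end{proof}

\begin{proof}[\textbf{\textup{Proof of Theorem~\ref{thm_pos}}}]
Let $t_*<T$ and $M\ge\max\{M(t_*),M_0\}$, and set $\beta:=\min_{|x|\le M^3}\rho_0$. For $M_0$ large we have $\beta\le1$.

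We begin by choosing a large cap. By the coarea formula,
\[
\int_{\beta/3}^{2\beta/3}\int_{\{\rho_0=b\}}\frac{ds}{|\nabla\rho_0|}\,db\le|\{\rho_0>\beta/3\}|\le\frac{3m}\beta .
\]
So for some regular value $b\in(\beta/3,2\beta/3)$, the inner integral is at most $P:=M\beta^{-2}$. The component of $\{\rho_0>b\}$ containing $B(0,M^3)$ is bounded. Its outer boundary encloses a cap $D\supset B(0,M^3)$ of period at most $P$. The diameter of $D$ is at most $P\|\nabla\rho_0\|_{L^\infty}$, and for $M_0$ large $D$ contains at least three quarters of the mass.

We claim that $t_*\le(MP)^{C_1+20}$, where we may assume $C_1\geq 1$. This implies \eqref{main_pos}. Suppose the claim is false, and set $\ell:=t_*/M^2$. We will show that
\begin{equation}\label{G_bd}
G(t):=\int_{D_t}|x_1|\,\rho(x,t)\,dx\le C\ell\quad\text{ for all }t\le t_*/2 .
\end{equation}

\noindent\textbf{Case 1.} The width of $D_t$ is at most $10\ell$. This holds in particular at $t=0$. By Lemma~\ref{lem_speed} with $f=1_{D_s}$ and $r=\infty$, the barycenter of $D_s$ has speed at most $CM|D|^{-1/2}\le CM^{-2}$. It therefore stays within $C\ell$ of the origin, and \eqref{G_bd} follows.

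\noindent\textbf{Case 2.} The width of $D_t$ exceeds $10\ell$. Let $t'<t$ be the last time at which Case 1 holds. For $s\in(t',t)$, we combine Proposition~\ref{prop_diffuse} with Lemma~\ref{lem_speed}, applied to $f=\rho1_{D_s}$ and $r=\kappa\ell/2$. This gives
\[
G'(s)\le\int_{D_s}\rho|u|\,dx\le CM\big(\kappa^{1/4}+(\kappa\ell)^{-1}\big)\le CM^{-2}.
\]
Hence $G(t)\le G(t')+CM^{-2}t_*\le C\ell$, which proves \eqref{G_bd}.

By \eqref{G_bd}, at each time $t\le t_*/2$ half of the mass lies in $\{|x_1|\le L\}$, where $L:=C\ell$. Apply \eqref{lin} with $\chi=\arctan(x_1/L)$ and integrate over $[0,t_*/2]$. We get
\[
\frac{mt_*}{8L}\le\pi M+\frac{CM^2t_*}{L^2},\quad\text{ and hence }\quad cM^2\le\pi M+\frac{CM^6}{t_*}.
\]
This is impossible for $M_0$ large, so the claim holds.

Finally, if $\rho_0\gtrsim(1+|x|)^{-N}$, then for large $M$ the right side of \eqref{main_pos} is at most $M^{C_*(3N+2)}$. This gives \eqref{rate2} with $\theta=1/(C_*(3N+2))$.
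\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem_test}}

Let $\varphi_0(s):=\sqrt{(1-s^2)_+}$, which belongs to $W^{1,3/2}(\R)$. For $z=y_1+iy_2\notin[-1,1]$, we have the classical formula
\[
\int_{-1}^1\frac{\varphi_0(s)}{z-s}\,ds=\pi\big(z-\sqrt{z^2-1}\big),
\]
where $\sqrt{z^2-1}=z(1-z^{-2})^{1/2}$ with the principal branch. Therefore
\[
k_{\varphi_0}=\tfrac12\operatorname{Re}\big(\sqrt{z^2-1}-z\big),\qquad\partial_1k_{\varphi_0}=\tfrac12\operatorname{Re}(1-z^{-2})^{-1/2}-\tfrac12 .
\]
The first formula shows that $k_{\varphi_0}\in C^{1/2}(\R^2)$. The principal square root has nonnegative real part, so $\partial_1k_{\varphi_0}\ge-\frac12$.

If $z-1\in B(10\kappa,5\kappa)$, then $1-z^{-2}=2(z-1)(1+O(\kappa))$, with $|z-1|\le15\kappa$ and $|\arg(z-1)|\le\pi/6$. So $\partial_1k_{\varphi_0}\ge c\kappa^{-1/2}$ on this disc for small $\kappa$. The same bound holds on the reflected disc, since $1-z^{-2}$ is even in $z$.

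Now take $\varphi_1\in C_c^\infty(-1,1)$ with $\int\varphi_1\,ds=\int\varphi_0\,ds$. The function $k_{\varphi_1}$ is bounded and Lipschitz on $\R^2$. Hence $\varphi:=\varphi_0-\varphi_1$ has all the required properties. \qed

\end{document}
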